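\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Lattice Gabor frames with rough windows]
{Lattice Gabor frames with rough windows in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Which windows $g\in L^2(\R^d)$ generate a Gabor frame over at least one
lattice? On the Shubin--Sobolev scale, the classical sufficient condition
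asks for more than $d$ derivatives and moments. We prove that in every
dimension, any number larger than $1/2$ is enough, and that most lattices
of large density then give an almost tight frame. In particular, every
nonzero window with finite uncertainty product generates a lattice Gabor
frame. For windows with two derivatives and moments, we obtain an almost
tight frame whose density is polynomial in the dimension and in the energy
of the window. The proofs use moment bounds over random lattices that
depend on the window only through its $L^2$ norm and, for the density
bound, the two-sided Kakeya theorem of Dhar and Dvir.
\end{abstract}

\maketitle

\section{Introduction}

Write $e(t)=e^{2\pi i t}$. For $z=(x,\xi)\in\R^d\times\R^d$, let
\[
\rho(z)f(t)=e\big(\xi\cdot(t-x/2)\big)\,f(t-x)
\]
be the time-frequency shift of $f\in L^2(\R^d)$ by $z$. A window
$g\in L^2(\R^d)$ and a lattice $\Lambda\subset\R^{2d}$ give rise to the
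\emph{Gabor system}
$\GG(g,\Lambda)=\{\rho(\lambda)g:\lambda\in\Lambda\}$. We denote by
$D(\Lambda)$ the density of $\Lambda$, that is, the reciprocal of its
covolume, and put
\[
N(g,\Lambda,f)=\Big(\frac1{D(\Lambda)}
\sum_{\lambda\in\Lambda}|\ip{f}{\rho(\lambda)g}|^2\Big)^{1/2}.
\]
The expression in parentheses is a Riemann sum for
$\int|\ip{f}{\rho(z)g}|^2dz=\|f\|^2\|g\|^2$. We would like to choose
$\Lambda$ so that this Riemann sum is accurate for all $f$ at once.

\begin{dfn}
The \emph{Bessel norm} and the \emph{distortion} of $\GG(g,\Lambda)$ are
\[
\beta(g,\Lambda)=\sup_{\|f\|=1}N(g,\Lambda,f),\qquad
\eta(g,\Lambda)=\sup_{\|f\|=1}\big|N(g,\Lambda,f)-\|g\|\big|.
\]
\end{dfn}

Thus $\GG(g,\Lambda)$ is a Bessel sequence exactly when
$\beta(g,\Lambda)<\infty$. If $\|g\|=1$ and $\eta(g,\Lambda)\le\eps<1$,
then it is a frame with bounds $(1\pm\eps)^2D(\Lambda)$.

The lattices for which $\GG(g,\Lambda)$ is a frame form the \emph{frame
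set} of $g$; see \cite{Gr14}. The first question about this set is whether
it is nonempty. We study this question in terms of the harmonic oscillator
$H=\pi|t|^2-\frac1{4\pi}\Delta$. The Shubin--Sobolev space $Q^s(\R^d)$
consists of the $g$ for which
\[
\|g\|_{Q^s}=\|H^{s/2}g\|<\infty,
\]
or equivalently, for which $g$ and $\hat g$ both have $s$ derivatives in
$L^2$. By a \emph{random lattice of density $D$} we mean one drawn from the
$\mathrm{SL}_{2d}(\R)$-invariant probability measure on lattices of that
density. Our first result shows that an amount of regularity independent of
the dimension makes the frame set large.

\begin{thm}\label{thm:rough}
Let $d\ge1$ and $\frac12<s\le1$. Let $g\in Q^s(\R^d)$ with $\|g\|=1$, and
let $\Lambda\subset\R^{2d}$ be a random lattice of density $D$. Then
$\GG(g,\Lambda)$ is almost surely a Bessel sequence. Moreover, for $D\ge1$
and $\eps\in(0,1)$,
\begin{equation}\label{eq:rough}
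\Pr\big(\eta(g,\Lambda)\ge\eps\big)\le
\frac{C(d,s)\,\|g\|_{Q^s}}{\eps}\;D^{-\frac{2s-1}{8d}}.
\end{equation}
\end{thm}

The case $s=1$ is the class of windows in the Balian--Low theorem.

\begin{cor}\label{cor:heis}
In every dimension, each nonzero $g\in L^2(\R^d)$ with
\[
\int|t|^2|g(t)|^2\,dt\cdot\int|\xi|^2|\hat g(\xi)|^2\,d\xi<\infty
\]
generates a Gabor frame over some lattice.
\end{cor}

Let us compare this with what was known. By the work of Feichtinger and
Gr\"ochenig \cite{FG}, a nonzero window in the Feichtinger algebra $M^1$
generates a frame over every sufficiently fine lattice. This covers $Q^s$
for $s>d$. Sufficient conditions for rectangular lattices were given by
Daubechies \cite{Da} and, for the amalgam space $W(L^\infty,\ell^1)$, by
Walnut \cite{Wa}; see \cite{Gr01} for an account of all these results. Each
of these conditions forces $g$ to be bounded. Indeed, if $\Lambda$ is a
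product of two lattices in $\R^d$, then boundedness of $g$ is necessary
even for the Bessel property. But $Q^s$ contains unbounded functions
whenever $s\le d/2$. For instance, Theorem~\ref{thm:rough} applies to
$|t|^{-a}e^{-|t|^2}$ for $0<a<\frac{d-1}2$, although no product lattice can
be used for these windows. To our knowledge, Corollary~\ref{cor:heis} was
open for all $d\ge2$. The converse problem, in which the lattice is given
and a regular window is sought, is the subject of the recent papers
\cite{DLT,CP}.

\subsection{Frames of polynomial density}
The density provided by \eqref{eq:rough} grows at least exponentially with
$d$. So does the density provided by the standard criterion for smooth
windows, which bounds Janssen's series \eqref{eq:janssen} term by term. On
a random lattice of density $D$, the resulting bound has mean
$D^{-1}\int|\ip{g}{\rho(z)g}|\,dz$, and Lieb \cite{Li} showed that this
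integral is at least $2^d$ for every unit vector $g$. Our second result
replaces the exponential by a polynomial.

\begin{thm}\label{thm:poly}
There is an absolute constant $C$ with the following property. Let
$d\ge50$ and $\eps\in(0,1)$, and let $g\in Q^2(\R^d)$ satisfy $\|g\|=1$ and
$\|Hg\|\le E$. Then there is a lattice $\Lambda\subset\R^{2d}$ with
\[
\eta(g,\Lambda)\le\eps\qquad\text{and}\qquad
D(\Lambda)\le C\,(dE)^6\,\eps^{-25}.
\]
\end{thm}

For $d<50$, a bound polynomial in $E/\eps$ follows from \eqref{eq:rough}
with $s=1$. If the fourth moments of $|g|^2$ and $|\hat g|^2$ in each
coordinate are bounded independently of $d$, then one can take $E=O(d)$,
and for fixed $\eps$ the density is $O(d^{12})$. No product structure or
symmetry of $g$ is needed. The exponents were chosen for simplicity.

\subsection{Non-lattice frames}
When $\Lambda$ may be an arbitrary countable family of points, no
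regularity is needed. Freeman and Speegle \cite{FS} deduced from the
solution of the Kadison--Singer problem that every bounded continuous frame
can be sampled to give a frame, and this applies to
$\{\rho(z)g\}_{z\in\R^{2d}}$ for all nonzero $g\in L^2$. Their method does
not produce a lattice. We do not know whether the exponent $1/2$ in
Theorem~\ref{thm:rough} can be lowered, or whether every nonzero $g\in L^2$
has a nonempty frame set.

\section{Techniques and Notation}

For $z=(x,\xi)$ and $z'=(x',\xi')$ let
$\sigma(z,z')=\xi\cdot x'-\xi'\cdot x$, so that
\begin{equation}\label{eq:weyl}
\rho(z)\rho(z')=e\big(\tfrac12\sigma(z,z')\big)\rho(z+z').
\end{equation}
The \emph{adjoint} of a lattice $\Lambda$ is
$\Lambda^\circ=\{\mu:\sigma(\mu,\Lambda)\subset\Z\}$. It is a rotation of
the dual lattice. If $\Lambda$ is a random lattice of density $D$, then
$\Lambda^\circ$ is a random lattice of density $1/D$. We write
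$\lambda_1(\Lambda)$ for the length of a shortest nonzero vector of
$\Lambda$. The \emph{height} $\hgt(T)$ of a rational subspace
$T\subset\R^k$ is the covolume of $T\cap\Z^k$ in $T$.

The \emph{ambiguity function} of $g$ is
\begin{equation}\label{eq:amb}
A_g(x,\xi)=\ip{g}{\rho(x,\xi)g}
=\int g(t+\tfrac x2)\,\overline{g(t-\tfrac x2)}\,e(-\xi\cdot t)\,dt .
\end{equation}
For a Schwartz function $g$, Janssen's representation of the frame operator
(see \cite{Ja,GK}) states that $N(g,\Lambda,f)^2=\ip{Sf}{f}$, where
\begin{equation}\label{eq:janssen}
S=\sum_{\mu\in\Lambda^\circ}A_g(\mu)\,\rho(\mu).
\end{equation}
In particular $\beta(g,\Lambda)^2=\|S\|$.

Let $h_\alpha$, $\alpha\in\Z_{\ge0}^d$, be the Hermite functions, so that
$Hh_\alpha=(|\alpha|+\frac d2)h_\alpha$, and let $\HH_E$ be the span of
those with $|\alpha|\le E$. Given $E_0\ge1$ we put $E_j=2^jE_0$ and split
$g=\sum_{j\ge0}g_j$, where $g_0\in\HH_{E_0}$ and
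$g_j\in\HH_{E_j}\ominus\HH_{E_{j-1}}$ for $j\ge1$. Then
\begin{equation}\label{eq:dyadic}
\|g-g_0\|\le E_0^{-s/2}\|g\|_{Q^s},\qquad
\|g_j\|\le E_{j-1}^{-s/2}\|g\|_{Q^s}\quad(j\ge1).
\end{equation}
Minkowski's inequality in $\ell^2(\Lambda)$ gives
$\beta(g,\Lambda)\le\sum_j\beta(g_j,\Lambda)$ and
\begin{equation}\label{eq:triangle}
\eta(g,\Lambda)\le\eta(g_0,\Lambda)+\|g-g_0\|
+\sum_{j\ge1}\beta(g_j,\Lambda).
\end{equation}

The main task is therefore to bound the Bessel norm of a unit vector in
$\HH_E$. About $E^d$ terms of \eqref{eq:janssen} matter for such a window.
If we control a moment of $S$ of order $k$, the passage to the operator
norm costs only a factor of about $E^{d/k}$. We show that on average over
lattices, a moment of order proportional to $d$ is bounded
\emph{independently of the window}. For Theorem~\ref{thm:rough} we average
over all lattices and reach $k=2d$, which accounts for the exponent $1/2$.

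For Theorem~\ref{thm:poly} we average over lattices with $L^\circ=L$. There
we reach $k=d-3$, with a good constant. For these lattices $S$ is
multiplication by a function $F$ on $\R^{2d}/L$, the squared modulus of a
Zak transform, and the moment bound shows that $\sup F$ is polynomial.
Passing to a lattice $\Lambda\supset L$ replaces $F$ by its average over
$\Lambda/L$, and it remains to make this average almost constant. Here we
follow Ordentlich, Regev and Weiss \cite{ORW}, who treated indicator
functions of convex bodies: one discretizes the torus to $\F_p^{2d}$ and
applies the next theorem.

\begin{thm}[Dhar and Dvir {\cite[Theorem III.3]{DD}}, in the form given in
{\cite[\S2]{ORW}}]\label{thm:DD}
Let $n\ge5$ and $\tau,\delta\in(0,1)$, and let $p>64n/(\tau\delta)^2$ be
prime. Let $\Omega\subset\F_p^n$ have density $\omega=|\Omega|/p^n$, and
let $4\le r\le n$ be an integer with $p^{r-3}\omega>1$. Then with
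probability greater than $1-\delta$, a uniformly random $r$-dimensional
subspace $V\subset\F_p^n$ satisfies
\[
\big|\,p^{-r}|(x+V)\cap\Omega|-\omega\,\big|\le\tau\omega
\qquad\text{for all }x\in\F_p^n.
\]
\end{thm}

We also use four classical facts from the geometry of numbers.
\begin{enumerate}
\item[(G1)] (Siegel \cite{Si}, Rogers \cite{Ro}.) Let $M\subset\R^n$ be a
random lattice of density $1/D$, let $1\le r<n$, and let $\phi$ be
integrable on $(\R^n)^r$. The sum of $\phi$ over linearly independent
$r$-tuples in $M$ has mean $D^{-r}\int\phi$.
\item[(G2)] (Schmidt \cite{Sc}.) A fixed lattice of rank $m$ has $O(Y^m)$
primitive sublattices of covolume at most $Y$, as $Y\to\infty$.
\item[(G3)] (Franke, Manin and Tschinkel \cite[\S2]{FMT}.) Let $k\ge3$ and
$1\le j<k$. Let $W$ range over the rational $j$-dimensional subspaces of
$\R^k\times\R^k$ on which $|x|^2-|y|^2$ vanishes. Then
$\sum_W\hgt(W)^{-u}<\infty$ for $u>2k-j-1$. (These subspaces are the
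rational points of a flag variety of $\mathrm{SO}(k,k)$, on which
$\hgt^{2k-j-1}$ is an anticanonical height.)
\item[(G4)] (Banaszczyk \cite{Ba}.) The covering radius of a lattice
$L\subset\R^{2d}$ is at most $d/\lambda_1(L^\circ)$.
\end{enumerate}

\section{Proofs of Main Results}

\subsection{Localization}

\begin{lem}\label{lem:decay}
Let $E\ge1$ and $g\in\HH_E$ with $\|g\|\le1$. Then $|A_g|\le1$, and
\[
|A_g(z)|\le e^{-8E}\,e^{-\pi|z|^2/8}\qquad\text{for }|z|\ge5\sqrt E.
\]
\end{lem}

\begin{proof}
The first bound is the Cauchy--Schwarz inequality. Let
$a_l=\sqrt\pi\,t_l+\partial_l/(2\sqrt\pi)$ be the annihilation operators.
Put $\zeta=\sqrt\pi(x+i\xi)$ and $b=\sum_l\bar\zeta_la_l$. Then
$\rho(z)=\exp(b^*-b)$ and $[b,b^*]=|\zeta|^2$, so normal ordering gives
\[
A_g(z)=e^{-|\zeta|^2/2}\,\ip{e^{b}g}{e^{-b}g}.
\]
The operator $b$ preserves $\HH_E$. Since $\sum_la_l^*a_l=H-\frac d2$, its
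norm there is at most $|\zeta|\sqrt E$. Hence
$|A_g(z)|\le\exp(-\frac12|\zeta|^2+2|\zeta|\sqrt E)$. If $|z|\ge5\sqrt E$
then $|\zeta|\ge8\sqrt E$, and the exponent is at most
$-\frac14|\zeta|^2\le-8E-\frac18|\zeta|^2$.
\end{proof}

For a Schwartz function $g$ and a lattice $M\subset\R^{2d}$, define
\begin{align*}
\Phi_g(\mu_1,\dots,\mu_k)&=
e\Big(\frac12\sum_{i<j}\sigma(\mu_i,\mu_j)\Big)\prod_{i=1}^kA_g(\mu_i),\\
\tau(g,M)&=\sum_{\substack{\mu_1,\dots,\mu_{2d}\in M\\
\mu_1+\dots+\mu_{2d}=0}}\Phi_g(\mu_1,\dots,\mu_{2d}).
\end{align*}

\begin{lem}\label{lem:norm}
Let $E\ge1$, let $g\in\HH_E$ with $\|g\|=1$, and suppose that
$M=\Lambda^\circ$ satisfies $\lambda_1(M)\ge a>0$. Then $\tau(g,M)\ge0$ and
\[
\beta(g,\Lambda)\le C(d,a)\,E^{1/4}\big(1+\tau(g,M)^{1/(4d)}\big).
\]
\end{lem}

\begin{proof}
Constants in this proof depend on $d$ and $a$. By \eqref{eq:weyl} and
\eqref{eq:janssen},
\[
S^d=\sum_{\nu\in M}c(\nu)\rho(\nu),\qquad
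c(\nu)=\sum_{\mu_1+\dots+\mu_d=\nu}\Phi_g(\mu_1,\dots,\mu_d).
\]
Replacing $(\mu_1,\dots,\mu_d)$ by $(-\mu_d,\dots,-\mu_1)$ shows that
$c(-\nu)=\overline{c(\nu)}$. Since $\sigma(\nu,-\nu)=0$, it follows that
\[
\tau(g,M)=\sum_\nu c(\nu)c(-\nu)=\sum_\nu|c(\nu)|^2 .
\]

Put $R=5\sqrt E$. A ball of radius $r\ge1$ contains $O(r^{2d})$ points of
$M$. So Lemma~\ref{lem:decay} gives $\sum_\mu|A_g(\mu)|=O(E^d)$ and
$\sum_{|\mu|>R}|A_g(\mu)|=O(e^{-8E})$. If $|\mu_1+\dots+\mu_d|>dR$ then
some $|\mu_i|$ exceeds $R$, and therefore
\[
\sum_{|\nu|>dR}|c(\nu)|=O\big(E^{d(d-1)}e^{-8E}\big)=O(1).
\]
There are $O(E^d)$ remaining terms. By the Cauchy--Schwarz inequality and
the self-adjointness of $S$,
\[
\beta(g,\Lambda)^{2d}=\|S^d\|\le\sum_\nu|c(\nu)|
=O\big(1+E^{d/2}\tau(g,M)^{1/2}\big).\qedhere
\]
\end{proof}

\subsection{Moments over all lattices}

Regard $(\mu_1,\dots,\mu_k)\in(\R^{2d})^k$ as a $2d\times k$ matrix. For a
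subspace $T\subset\R^k$, let $T^{2d}$ be the space of such matrices with
all rows in $T$, equipped with its Euclidean measure; define $T^d$ in the
same way. The next lemma is the reason that the moments do not depend on
the window. The computation is an instance of the description of
metaplectic operators by Cayley transforms; see \cite{Ho}.

\begin{lem}\label{lem:cayley}
For every Schwartz function $g$ and every subspace $T\subset\R^k$,
\[
\Big|\int_{T^{2d}}\Phi_g\Big|\le2^{d\dim T}\,\|g\|^{2k}.
\]
\end{lem}

\begin{proof}
Write $\mu_i=(x_i,\xi_i)$, and collect the $x_i$ and the $\xi_i$ into
$x,\xi\in(\R^k)^d$. Let $G=g^{\otimes k}$, a function on $(\R^k)^d$. Let
$\Theta$ be the antisymmetric $k\times k$ matrix with entries
$\operatorname{sgn}(j-i)$, acting on each of the $d$ copies of $\R^k$. Then
$\sum_{i<j}\sigma(\mu_i,\mu_j)=\xi\cdot\Theta x$, and \eqref{eq:amb} gives
\[
\Phi_g(x,\xi)=\int_{(\R^k)^d}G(t+\tfrac x2)\,\overline{G(t-\tfrac x2)}\;
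e\big(-\xi\cdot(t-\tfrac12\Theta x)\big)\,dt .
\]
Let $\Theta_T:T\to T$ be $\Theta$ followed by orthogonal projection to $T$.
Write $t=u+y$ with $u\in T^d$ and $y\in(T^\perp)^d$. For $x,\xi\in T^d$ the
phase is $-\xi\cdot(u-\frac12\Theta_Tx)$. Fourier inversion on $T^d$ yields
\[
\int_{T^{2d}}\Phi_g=\int_{T^d}\int_{(T^\perp)^d}
G\big(y+\tfrac12(\Theta_T+I)x\big)\,
\overline{G\big(y+\tfrac12(\Theta_T-I)x\big)}\,dy\,dx .
\]
Since $\Theta_T$ is antisymmetric, $|\det(\Theta_T\pm I)|\ge1$. Each of the
two factors therefore has squared $L^2$ norm at most $2^{d\dim T}\|G\|^2$
as a function of $(x,y)$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}\label{prop:haar}
Let $g$ be a Schwartz function with $\|g\|=1$, and let $M\subset\R^{2d}$ be
a random lattice of density $1/D$. Then
\[
\Ex\,\tau(g,M)\le C(d)\max(1,D^{-2d}).
\]
\end{prop}

\begin{proof}
Put $k=2d$, and let $\Sigma\subset\R^k$ be the hyperplane on which the
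coordinates sum to zero. The rows of a tuple occurring in $\tau(g,M)$ span
a subspace $T\subset\Sigma$. This subspace is rational, because it is also
spanned by the rows of the integer matrix that expresses the tuple in a
basis of $M$. Fix $T$, let $r=\dim T\le2d-1$, and let $u^1,\dots,u^r$ be a
basis of $T\cap\Z^k$. The formula $\mu_i=\sum_lu^l_iw_l$ is a bijection
between linearly independent tuples $(w_1,\dots,w_r)\in M^r$ and tuples in
$M^k$ with row space $T$. As a map $(\R^{2d})^r\to T^{2d}$, it has Jacobian
$\hgt(T)^{2d}$. By (G1),
\[
\Ex\,\tau(g,M)=\sum_{T\subset\Sigma}
D^{-\dim T}\,\hgt(T)^{-2d}\int_{T^{2d}}\Phi_g ,
\]
where $T=0$ contributes $1$. The lattice $\Sigma\cap\Z^k$ has rank $2d-1$,
so $\sum_T\hgt(T)^{-2d}<\infty$ by (G2). Since $\Phi_g$ is a Schwartz
function, the integrals $\int_{T^{2d}}|\Phi_g|$ are bounded uniformly in
$T$, which justifies exchanging sum and expectation.
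Lemma~\ref{lem:cayley} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
Let $M=\Lambda^\circ$, and decompose $g$ with $E_0=\max(1,D^{1/(2d)})$.
Omitting the indices for which $g_j=0$, put
\[
X=\sum_{j\ge1}E_j^{1/4}\,\|g_j\|\,
\Big(1+\tau\big(g_j/\|g_j\|,M\big)^{1/(4d)}\Big).
\]
By Proposition~\ref{prop:haar}, Jensen's inequality and \eqref{eq:dyadic},
and because $s>\frac12$, we have $\Ex X<\infty$. Hence $X$ is almost surely
finite. Lemma~\ref{lem:norm} with $a=\lambda_1(M)$ then shows that
$\sum_j\beta(g_j,\Lambda)<\infty$. This proves the first assertion.

Now let $D\ge1$, and let constants depend only on $d$ and $s$. The same
estimates give
\[
\Ex X+\|g-g_0\|=O\big(E_0^{\frac14-\frac s2}\|g\|_{Q^s}\big)
=O\big(D^{-\frac{2s-1}{8d}}\|g\|_{Q^s}\big).
\]
By \eqref{eq:janssen} and the inequality
$|\sqrt u-\sqrt v|^2\le|u-v|$, we have
$\eta(g_0,\Lambda)^2\le\sum_{\mu\in M\setminus\{0\}}|A_{g_0}(\mu)|$. So by
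(G1) and Lemma~\ref{lem:decay},
\[
\Ex\,\eta(g_0,\Lambda)\le\Big(\frac1D\int|A_{g_0}|\Big)^{1/2}
=O\big((E_0^d/D)^{1/2}\big)=O(D^{-1/4}).
\]
Also by (G1), $\Pr(\lambda_1(M)<1)=O(1/D)$. When $\lambda_1(M)\ge1$,
Lemma~\ref{lem:norm} and \eqref{eq:triangle} give
\[
\eta(g,\Lambda)\le\eta(g_0,\Lambda)+\|g-g_0\|+O(X).
\]
Since $\|g\|_{Q^s}\ge2^{-1/2}$ and $\frac{2s-1}{8d}\le\frac14$, the bound
\eqref{eq:rough} follows from Markov's inequality.
\end{proof}

\subsection{Zak transforms}

For $h>0$ and a real symmetric $d\times d$ matrix $B$, let
\[
L=L_{h,B}=\big\{\big(hm,\;h^{-1}(Bm+n)\big):m,n\in\Z^d\big\}.
\]
This lattice has covolume one and $\sigma$ is integral on it, so
$L^\circ=L$. For a continuous, rapidly decreasing $f$, define
\[
\ell(f)=h^{d/2}\sum_{m\in\Z^d}f(hm)\,e(-\tfrac12m\cdot Bm),
\qquad Zf(z)=\ell(\rho(z)f).
\]
The points $(hu,w/h)$ with $u,w\in[0,1)^d$ form a fundamental domain for
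$L$, and
\begin{equation}\label{eq:zak}
|Zf(hu,w/h)|=h^{d/2}\Big|\sum_{m\in\Z^d}f\big(h(m-u)\big)\,
e\big(w\cdot m-\tfrac12m\cdot Bm\big)\Big|.
\end{equation}

Shifting the index of summation shows that $\ell\circ\rho(\mu)=\pm\ell$ for
$\mu\in L$. By \eqref{eq:weyl}, the product $Zf\cdot\overline{Zg}$ is
therefore $L$-periodic, and
\[
Z(\rho(\mu)g)(z)=\pm e(\sigma(z,\mu))\,Zg(z),\qquad
|Z(\rho(z')g)(z)|=|Zg(z+z')|
\]
for $\mu\in L$ and $z'\in\R^{2d}$. From \eqref{eq:zak} we get
$\int_{\R^{2d}/L}|Zf|^2=\|f\|^2$. The functions $e(\sigma(\cdot,\mu))$,
$\mu\in L$, are the characters of $\R^{2d}/L$. By polarization, the Fourier
coefficients of $Zf\cdot\overline{Zg}$ are thus $\pm\ip{f}{\rho(\mu)g}$. In
particular, those of $|Zg|^2$ are $\pm A_g(\mu)$. For Schwartz $f,g$ and
any lattice $\Lambda\supset L$, Parseval's identity on each coset of $L$
gives
\begin{equation}\label{eq:multiplier}
N(g,\Lambda,f)^2=\int_{\R^{2d}/L}|Zf(z)|^2\,
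\frac1{[\Lambda:L]}\sum_{\gamma\in\Lambda/L}|Zg(z+\gamma)|^2\,dz .
\end{equation}

From now on $B$ is random: its entries on and above the diagonal are
independent and uniform in $[0,2]$. The following counterpart of
Proposition~\ref{prop:haar} is proved in \S\ref{sec:moments}.

\begin{prop}\label{prop:zak}
Let $d\ge6$ and $k=d-3$. For every Schwartz function $f$,
\[
\limsup_{h\to0}\;\Ex\int_{\R^{2d}/L}|Zf|^{2k}\le2^{k+1}\,k!\,\|f\|^{2k}.
\]
\end{prop}

\begin{cor}\label{cor:flat}
Let $d\ge50$, $E_0\ge d$ and $E_j=2^jE_0$, and let $g_j\in\HH_{E_j}$ for
$0\le j\le J$. Then there is a lattice $L=L_{h,B}$ such that
\begin{gather}
\lambda_1(L)\ge\frac{\sqrt d}5,\qquad
\sum_{\mu\in L\setminus\{0\}}e^{-\pi|\mu|^2/8}\le4\cdot8^d,
\label{eq:goodL}\\
\sup|Zg_j|^2\le100\,d\,E_j^{12/11}\,\|g_j\|^2\qquad(0\le j\le J).
\label{eq:flat}
\end{gather}
\end{cor}

\begin{proof}[Proof (assuming Proposition~\ref{prop:zak})]
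Let $\gamma_E(z)=E^de^{-\pi E|z|^2}$, a probability density on $\R^{2d}$.
By Mehler's formula, the operator $\int\gamma_E(z)\rho(z)\,dz$ multiplies
$h_\alpha$ by
\[
\Big(\frac{2E}{2E+1}\Big)^d\Big(\frac{2E-1}{2E+1}\Big)^{|\alpha|}.
\]
For $d,|\alpha|\le E$ this is at least $e^{-1/2}/3>1/5$. Hence
\[
g_j=\int\gamma_{E_j}(z)\rho(z)f_j\,dz,\qquad
f_j\in\HH_{E_j},\quad\|f_j\|\le5\|g_j\|.
\]

If $m,n\in\Z^d$ are nonzero, then $n\cdot Bm$ is a nonzero integral linear
form in the entries of $B$. So $Bm$ is uniform modulo $\Z^d$, and for $c>0$,
\[
\Ex\sum_{\mu\in L\setminus\{0\}}e^{-\pi c|\mu|^2}
=\sum_{n\ne0}e^{-\pi c|n|^2/h^2}
+c^{-d/2}h^d\sum_{m\ne0}e^{-\pi ch^2|m|^2}
\xrightarrow[h\to0]{}c^{-d}.
\]
We use this with $c=\frac18$ and $c=8$, together with
Proposition~\ref{prop:zak} and Markov's inequality. Since
$\frac14+2^{-d}+\sum_{j\ge0}2^{-j-2}<1$, for small $h$ there is a $B$ for
which the second inequality in \eqref{eq:goodL} holds, and also
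\[
\sum_{\mu\in L\setminus\{0\}}e^{-8\pi|\mu|^2}\le4^{-d},\qquad
\int_{\R^{2d}/L}|Zf_j|^{2k}\le2^{j+k+3}\,k!\,\|f_j\|^{2k}
\]
for all $j\le J$. The first of these gives
$\lambda_1(L)^2\ge d\log4/(8\pi)\ge d/25$.

By Poisson summation, the $L$-periodization of $\gamma_{E_j}$ is largest at
the origin, where it is at most $2E_j^d$. Jensen's inequality now gives
\begin{align*}
|Zg_j(z)|^{2k}&\le\int\gamma_{E_j}(z')\,|Zf_j(z+z')|^{2k}\,dz'\\
&\le2E_j^d\cdot2^{j+k+3}\,k!\,\|f_j\|^{2k}
\le16\,E_j^{d+1}\big(50\,d\,\|g_j\|^2\big)^k .
\end{align*}
As $16^{1/k}\le2$ and $\frac{d+1}{d-3}\le\frac{12}{11}$, this proves
\eqref{eq:flat}.
\end{proof}

\subsection{From bounded to almost constant}

\begin{prop}\label{prop:smooth}
Let $d\ge3$, $K,R\ge1$ and $\eps\in(0,\frac12)$. Let $L\subset\R^{2d}$
satisfy $L^\circ=L$ and $\lambda_1(L)\ge\sqrt d/5$. Let
$F(z)=\sum_{\mu\in L}a_\mu e(\sigma(z,\mu))$ satisfy
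\[
0\le F\le K,\qquad a_0\le1,\qquad\sum_{|\mu|>R}|a_\mu|\le\eps .
\]
Put $m=1+2\eps^{-1}\log(K/\eps)$, and let $p$ be a prime with
\begin{equation}\label{eq:p}
p>\max\Big\{\sqrt{K/\eps},\;\;63R\sqrt d,\;\;512\,d\,m^2\eps^{-2}\Big\}.
\end{equation}
Then there is a lattice $\Lambda$ with $L\subset\Lambda\subset\frac1pL$ and
$[\Lambda:L]=p^5$, such that
\[
\Big|p^{-5}\sum_{\gamma\in\Lambda/L}F(z+\gamma)-a_0\Big|\le29\eps
\qquad\text{for all }z\in\R^{2d}.
\]
\end{prop}

\begin{proof}
Let $\Gamma=(\frac1pL)/L\cong\F_p^{2d}$. For a subspace $V\subset\Gamma$
and a function $\phi$, write $\phi_V(z)$ for the average of $\phi$ over
$z+V$. Write $\overline\phi$ for the average of $\phi$ over $\Gamma$. We
have $\overline F=\sum_{\mu\in pL}a_\mu$. Since $p\lambda_1(L)>R$, it
follows that $|\overline F-a_0|\le\eps$, and so $\overline F\le2$.

We first work on $\Gamma$. Put $t_{-1}=0$ and $t_i=\eps(1+\eps)^i$ for
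those $i\ge0$ with $\eps(1+\eps)^i\le K$; there are at most $m$ of them.
Let
\[
\Omega_i=\{z\in\Gamma:F(z)\ge t_i\},\qquad
\phi=\sum_{i\ge0}(t_i-t_{i-1})\mathbf 1_{\Omega_i},
\]
so that $0\le F-\phi\le\eps\phi+\eps$ on $\Gamma$. Let $\omega_i$ be the
density of $\Omega_i$. If $\omega_i\ge\eps/K$, put $\Omega_i'=\Omega_i$.
Otherwise choose $\Omega_i'\supset\Omega_i$ of density between $\eps/K$ and
$2\eps/K$; this is possible because $|\Gamma|\eps/K>1$.

By \eqref{eq:p}, Theorem~\ref{thm:DD} applies to each $\Omega_i'$ with
$n=2d$, $r=5$, $\tau=\eps$ and $\delta=1/(2m)$. By the union bound, a
single $5$-dimensional subspace $V$ satisfies its conclusion for all $i$.
Whether or not $\Omega_i$ was enlarged, we obtain
\[
\big|(\mathbf 1_{\Omega_i})_V-\omega_i\big|\le\eps\omega_i+4\eps/K
\qquad\text{on }\Gamma.
\]
The weights $t_i-t_{i-1}$ sum to at most $K$, so
$|\phi_V-\overline\phi|\le6\eps$, and in particular $\phi_V\le5$. Both
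$F_V-\phi_V$ and $\overline F-\overline\phi$ therefore lie in $[0,6\eps]$.
Altogether, $|F_V-a_0|\le13\eps$ on $\Gamma$.

It remains to pass to the whole torus. The Fourier series of $F_V$ is
obtained from that of $F$ by deleting terms. Let $P$ be the sum of its
terms with $0<|\mu|\le R$. Then $|F_V-a_0-P|\le\eps$ everywhere, so
$|P|\le14\eps$ on $\Gamma$. By Bernstein's inequality along lines, $P$ is
Lipschitz with constant $2\pi R\sup|P|$. By (G4), every point is within
distance $5\sqrt d/p$ of $\frac1pL$. Thus
\[
\sup|P|\le14\eps+\frac{10\pi R\sqrt d}{p}\sup|P|
\le14\eps+\frac12\sup|P| .
\]
So $\sup|P|\le28\eps$, and we take $\Lambda$ to be the preimage of $V$ in
$\frac1pL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly} (assuming
Proposition~\ref{prop:zak})]
After rescaling $\eps$, it suffices to assume $\eps<\frac1{60}$ and obtain
$\eta(g,\Lambda)\le60\eps$. Note that $E\ge d/2$, since $H\ge d/2$. Put
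\[
E_0=\big(60\sqrt d\,E/\eps\big)^{11/5},\qquad
K=100\,d\,E_0^{12/11},\qquad R=5\sqrt{E_0},
\]
and decompose $g=\sum_jg_j$ accordingly. We have $E_0\ge\max(d,E/\eps)$.
By \eqref{eq:dyadic} with $s=2$,
\[
\|g-g_0\|\le\eps,\qquad\|g_j\|\le2E/E_j\quad(j\ge1).
\]
The first two terms in \eqref{eq:p} are
$O(d^{11/10}E^{6/5}\eps^{-17/10})$, and the third is
$O(d\,\eps^{-4}\log^2(E/\eps))$, with absolute constants. By Bertrand's
postulate there is a prime $p=O\big((dE)^{6/5}\eps^{-5}\big)$ satisfying
\eqref{eq:p}.

Fix $J$, and let $L$ be given by Corollary~\ref{cor:flat}. The function
$F=|Zg_0|^2$ takes values in $[0,K]$ and has Fourier coefficients
$\pm A_{g_0}(\mu)$, with $a_0=\|g_0\|^2$. By Lemma~\ref{lem:decay} and
\eqref{eq:goodL},
\[
\sum_{|\mu|>R}|A_{g_0}(\mu)|\le4\cdot8^d\,e^{-8E_0}\le e^{-E_0}\le\eps .
\]
Proposition~\ref{prop:smooth} provides a lattice $\Lambda_J$ of density
$p^5$ with $\lambda_1(\Lambda_J)\ge\sqrt d/(5p)$. By \eqref{eq:multiplier}
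and \eqref{eq:flat}, every Schwartz function $f$ with $\|f\|=1$ satisfies
\begin{equation}\label{eq:finiteJ}
\begin{gathered}
\big|N(g_0,\Lambda_J,f)^2-\|g_0\|^2\big|\le29\eps,\\
N(g_j,\Lambda_J,f)\le20\sqrt d\,E\,E_j^{-5/11}\qquad(1\le j\le J).
\end{gathered}
\end{equation}

By Mahler's compactness criterion, a subsequence of the $\Lambda_J$
converges to a lattice $\Lambda$ of density $p^5=O((dE)^6\eps^{-25})$. For
Schwartz $f$, each $N(g_j,\cdot,f)$ is continuous on the space of lattices.
So \eqref{eq:finiteJ} holds for $\Lambda$ and all $j$, and by density it
holds for all unit vectors $f\in L^2$. Since $\|g_0\|\ge\frac12$, we get
$\eta(g_0,\Lambda)\le58\eps$. Moreover,
\[
\sum_{j\ge1}\beta(g_j,\Lambda)
\le20\sqrt d\,E\,E_0^{-5/11}\sum_{j\ge1}2^{-5j/11}
\le60\sqrt d\,E\,E_0^{-5/11}=\eps .
\]
Now \eqref{eq:triangle} gives $\eta(g,\Lambda)\le60\eps$.
\end{proof}

\subsection{Moments of the Zak transform}\label{sec:moments}

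In this subsection we prove Proposition~\ref{prop:zak}. Related moments of
small order over random symplectic lattices were studied in \cite{CIBA,CH},
in connection with quantum designs. The count below follows the pattern of
the Siegel--Weil formula, but uses only upper bounds. We begin with a
consequence of Kneser's neighbour construction \cite{Kn}. Call a lattice
$U\subset\R^k$ \emph{self-dual} if it equals its Euclidean dual $U^*$.

\begin{lem}\label{lem:kneser}
Let $U_0\subset\R^k$ be self-dual, and let $q\ge1$. There are at most
$q^{k+1}$ self-dual lattices $U$ with $[U:U\cap U_0]=q$.
\end{lem}

\begin{proof}
We use induction on $q$, for all $U_0$ simultaneously. The case $q=1$ is
clear. Let $p$ be the least prime factor of $q>1$. Given $U$, choose
$v\in U$ of order $p$ modulo $U\cap U_0$, and put
\[
U'=\{x\in U_0:x\cdot v\in\Z\},\qquad U_1=U'+\Z v .
\]
Since $v\notin U_0^*$ and $pv\in U_0^*$, the lattice $U'$ has index $p$ in
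$U_0$. It contains $U\cap U_0$, and hence $pv$, so it also has index $p$ in
$U_1$. Thus $U_1$ is integral of covolume one, and so is self-dual.
Moreover $U\cap U_1=(U\cap U_0)+\Z v$ has index $q/p$ in $U$.

There are at most $2p^{k-1}$ possibilities for $U'$. The group $U_1/U'$ is
a subgroup of order $p$ of $(U')^*/U'$, which has order $p^2$, and it
differs from $U_0/U'$. This leaves at most $p$ possibilities for it. So
there are at most $2p^k\le p^{k+1}$ possibilities for $U_1$, and by
induction each accounts for at most $(q/p)^{k+1}$ lattices $U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zak}]
Write $\|f\|_h=(\Ex\int|Zf|^{2k})^{1/(2k)}$ for $0<h\le1$. This is a
seminorm, and it is invariant under translations of $f$.

Suppose first that $f$ is continuous and supported in $[-r,r]^d$, with
$|f|\le1$. Implied constants may depend on $d$ and $r$. For
$u\in[0,1)^d$ and an integer $d\times k$ matrix $X$ with columns
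$m_1,\dots,m_k$, put $G_u(X)=\prod_i|f(h(m_i-u))|$. This vanishes unless
$X$ lies in the set $\mathcal B$ of integer matrices with entries at most
$(r+1)/h$ in absolute value. Expand the $2k$-th power of \eqref{eq:zak} as
a sum over pairs $X,Y\in\mathcal B$. Averaging over $B$ leaves only the
pairs with $XX^{\mathsf T}=YY^{\mathsf T}$. Using
$2G_u(X)G_u(Y)\le G_u(X)^2+G_u(Y)^2$, we obtain
\begin{equation}\label{eq:count}
\|f\|_h^{2k}\le\sup_u\;h^{dk}
\sum_{\substack{X,Y\in\mathcal B\\XX^{\mathsf T}=YY^{\mathsf T}}}G_u(X)^2 .
\end{equation}
We will twice use the following standard fact. If a lattice of rank $j$ and
covolume $v$ contains $j$ independent vectors of length $O(1/h)$, then
$v=O(h^{-j})$, and the lattice has $O(h^{-j}/v)$ points of length $O(1/h)$.

Consider the terms in which $X$ has rank $j<k$. For $j=0$ there is only
one. For $j\ge1$, the rows of the $d\times2k$ matrix $(X\,|\,Y)$ span a
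rational subspace $W$ on which $|x|^2-|y|^2$ vanishes. Projection to the
first $k$ coordinates is injective on such a subspace, so $\dim W=j$. Put
$u_j=\max(d,2k-j)$. By the fact above and (G3), the number of these terms
is
\[
O\Big(\sum_{\hgt(W)=O(h^{-j})}\Big(\frac{h^{-j}}{\hgt(W)}\Big)^{d}\Big)
=O\Big(\sum_W\Big(\frac{h^{-j}}{\hgt(W)}\Big)^{u_j}\Big)
=O(h^{-ju_j}).
\]
We have $jd<dk$ and $j(2k-j)\le k^2<dk$. So the terms of rank less than $k$
contribute $O(h)$ to \eqref{eq:count}.

If $X$ has rank $k$, then $Y=XO$ for a unique rational orthogonal matrix
$O$. The lattice of row vectors $U=\Z^kO^{-1}$ is self-dual, and the rows
of $X$ lie in $U\cap\Z^k$. Each $U$ arises from at most $2^kk!$ matrices
$O$, this being the number of isometries of $\Z^k$. Let $q(U)$ be the index
of $U\cap\Z^k$ in $U$, which equals its index in $\Z^k$, and let
\[
I_h(U)=\sup_u\;h^{dk}\sum_XG_u(X)^2,
\]
the sum being over $X$ of rank $k$ with rows in $U\cap\Z^k$. By the fact
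above, $I_h(U)=O(q(U)^{-d})$ uniformly in $h$ and $U$. For fixed $U$,
dropping the rank condition gives a Riemann sum, and so
\[
\limsup_{h\to0}I_h(U)\le q(U)^{-d}\,\|f\|^{2k}.
\]
By Lemma~\ref{lem:kneser} and the choice $k=d-3$,
\[
\sum_Uq(U)^{-d}\le\sum_{q\ge1}q^{k+1-d}=\frac{\pi^2}6<2 .
\]
Dominated convergence now proves the proposition for this $f$, and by
homogeneity for all continuous $f$ of compact support. The same estimates
show that $\|f\|_h\le C(d)\sup|f|$ for all $h\le1$ whenever $f$ is
continuous and supported in a translate of $[-1,1]^d$.

Finally let $f$ be a Schwartz function. Take a continuous partition of
unity $(\chi_m)_{m\in\Z^d}$ with $\chi_m$ supported in $m+[-1,1]^d$, and
put $f_r=\sum_{|m|\le r}\chi_mf$. Then $\|f_r\|\le\|f\|$, and
\[
\sup_{h\le1}\|f-f_r\|_h\le C(d)\sum_{|m|>r}\sup|\chi_mf|
\xrightarrow[r\to\infty]{}0 .
\]
The bound for $f$ therefore follows from the bound for $f_r$.
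\end{proof}

\end{document}
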